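\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ext}{\mathrm{Ext}}

\title[Simply connected varieties without liftable covers]{Simply connected varieties that are not rationally dominated by liftable varieties}
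\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. Van Dobben de Bruyn found surfaces over $k$ which are not dominated by any smooth proper variety that lifts to characteristic zero. His obstruction comes from the fundamental group. We show that the phenomenon does not depend on the fundamental group. We construct a simply connected smooth projective surface which receives no dominant rational map from a liftable smooth proper variety. More generally, every smooth projective variety of dimension at least two has a finite cover, with the same fundamental group, in which the only subvarieties dominated by liftable varieties are points and curves. The liftings may be formal and arbitrarily ramified, or they may be liftings to $W_2(k)$ only. The proof rests on an obstruction to lifting which comes from prismatic cohomology and is expressed by pull-backs of tangent bundles.
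\end{abstract}

\maketitle

\section{Introduction}
J.-P. Serre \cite{Se} gave the first smooth projective variety in characteristic $p$ which does not lift to characteristic zero. It is a quotient of a liftable variety, and it was long an open problem whether every variety is dominated by a liftable one. R. van Dobben de Bruyn \cite{vD} answered this in the negative: a sufficiently general surface in the cube of a supersingular curve of genus at least two is a counterexample. His proof uses the pro-$\ell$ fundamental group to lift morphisms onto curves of genus at least two. It therefore says nothing about a simply connected variety. It also leaves open the case of formal liftings, and the question of B. Bhatt \cite[Remark 5.5.5]{Bh} on liftings modulo $p^2$; see \cite[Remark 6.6]{vD}. The obstruction of Esnault--Srinivas--Stix \cite{ESS} is likewise carried by the fundamental group. Many simply connected varieties are known not to lift, see for example \cite{Hi}, \cite{LS}, \cite{AZ} and the recent work \cite{HZ}. These results concern the lifting of the variety itself, and several of the examples are even rational. As far as we know, it was unknown whether every simply connected variety is rationally dominated by a liftable one. This is the problem treated here.

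Throughout, $k$ is an algebraically closed field of characteristic $p>0$, for instance $\overline{\F}_p$. The prime $p=2$ is allowed. Varieties are integral, $F$ is the absolute Frobenius, and $\pi_1$ is the \'etale fundamental group. We call a smooth variety $Y/k$ \emph{liftable} if at least one of the following holds:
\begin{itemize}
\item[(a)] $Y$ has a flat lifting to $W_2(k)$;
\item[(b)] there are an algebraically closed field $k'\supset k$ and a complete discrete valuation ring $V$ of characteristic zero with residue field $k'$, such that $Y_{k'}$ is the closed fiber of a smooth formal $V$-scheme.
\end{itemize}
No bound is put on the ramification of $V$. An algebraic or formal lifting over any complete noetherian local ring in which $p$ is not nilpotent gives (b) after a base change.

\begin{theorem}[Theorem \ref{surface}]\label{intro surface}
There is a smooth projective surface $S$ over $k$ with $\pi_1(S)=1$ which admits no dominant rational map from a liftable smooth proper variety.
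\end{theorem}

In particular, the two questions left open in \cite[Remark 6.6]{vD} have negative answers, and this is so already for simply connected surfaces. From $S$ we derive a statement about all varieties and all their subvarieties.

\begin{theorem}[Theorem \ref{covers}]\label{intro covers}
Let $Z/k$ be a smooth projective variety of dimension at least two. There are a smooth projective variety $X$ and a finite surjective morphism $X\to Z$ with $\pi_1(X)\cong\pi_1(Z)$, such that every rational map from a liftable smooth proper variety to $X$ has image of dimension at most one.
\end{theorem}

The bound is sharp, since smooth projective curves lift.

\begin{corollary}[Corollary \ref{groups}]
In each dimension $n\geq 2$, the varieties $X$ with this property realize all fundamental groups of smooth projective varieties over $k$.
\end{corollary}

In place of the fundamental group we use the following obstruction.

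\begin{theorem}[Theorem \ref{obstruction}]\label{intro obstruction}
Let $Y$ be a liftable smooth variety, and let $g:Y\to\sX$ be a nonconstant morphism to a smooth Deligne--Mumford stack over $k$. Then
$$
H^1(Y,g^*T_{\sX})\neq0\qquad\text{or}\qquad H^0(Y,\Omega_Y\otimes g^*T_{\sX})\neq0 .
$$
\end{theorem}

Neither $g$ nor $\sX$ is assumed to lift, and $\sX$ need not be separated. The last point is what produces simply connected examples. Root stacks over the compactified Drinfeld half-plane have cotangent bundles which are extensions of ample line bundles, so that Theorem \ref{intro obstruction} applies to their covers after a Frobenius twist. We glue two such root stacks, with coprime orders along the same divisor. The positivity survives the gluing, and the fundamental group does not.

The paper has four more sections. Section 2 proves Theorem \ref{intro obstruction} and a vanishing lemma. Section 3 introduces a class of finite covers of the Drinfeld plane and shows that none of them is dominated by a liftable variety. Section 4 finds a simply connected surface in this class. Section 5 contains Theorem \ref{intro covers} and two further consequences.

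\section{An obstruction to lifting}
In this section $Y$ is a smooth variety over $k$, and $\sX$ is a smooth Deligne--Mumford stack of finite type over $k$, possibly not separated. Sheaves on $Y$ are taken in the \'etale topology. A morphism $g:Y\to\sX$ gives a sheaf of $k$-algebras and a homomorphism
$$
\sR=g^{-1}\sO_{\sX},\qquad \alpha:\sR\to\sO_Y .
$$
As $k$ is perfect, the cotangent complex of $\sR$ over $k$, and also over $\F_p$, is the finite locally free $\sR$-module $\Omega_{\sR}=g^{-1}\Omega_{\sX}$. We say that $g$ is \emph{nonconstant} if the image of $\alpha$ is not contained in the constant sheaf $k$.

\begin{definition}
A vector bundle $\sE$ on $Y$ is called \emph{negligible} if
$$H^1(Y,\sE)=0\quad\text{and}\quad H^0(Y,\Omega_Y\otimes\sE)=0.$$
\end{definition}

An extension of negligible bundles is negligible.

\begin{theorem}\label{obstruction}
If $Y$ is liftable and $g:Y\to\sX$ is nonconstant, then $g^*T_{\sX}$ is not negligible.
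\end{theorem}

The case of a lifting to $W_2(k)$ follows from the next two lemmas. The first one needs no lifting.

\begin{lemma}\label{root}
Let $g:Y\to\sX$ be nonconstant. There are an integer $r\geq0$ and a vector bundle $\sE$ on $Y$ such that $F^{r*}\sE\cong g^*T_{\sX}$ and $H^0(Y,\Omega_Y\otimes\sE)\neq0$.
\end{lemma}
\begin{proof}
The intersection of the subsheaves $\sO_Y^{p^r}\subset\sO_Y$ is $k$. So there is a largest $r$ for which $\alpha$ takes values in $\sO_Y^{p^r}$. Taking $p^r$-th roots gives a ring homomorphism $\beta:\sR\to\sO_Y$ with $\beta(x)^{p^r}=\alpha(x)$. Let $\sE$ be the dual of $\Omega_{\sR}\otimes_{\sR,\beta}\sO_Y$. Then $F^{r*}\sE\cong g^*T_{\sX}$. The map $d\circ\beta:\sR\to\Omega_Y$ is a derivation with respect to $\beta$, so it defines a homomorphism $\sE^\vee\to\Omega_Y$. It is nonzero because $\ker d=\sO_Y^p$ and $r$ is maximal.
\end{proof}

The second lemma is Raynaud's argument in \cite{DI}, in the form for vector bundles used by Arapura \cite{Ar}. It compares the cohomology of two consecutive terms of a Higgs--de Rham sequence \cite{LSZ} with zero Higgs fields.

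\begin{lemma}\label{flow}
Suppose that $Y$ lifts to $W_2(k)$. If $F^*\sE$ is negligible, then so is $\sE$.
\end{lemma}
\begin{proof}
By \cite[Th\'eor\`eme 2.1]{DI}, the lifting gives an isomorphism
$$\tau_{\leq1}F_*\Omega_Y^\bullet\cong\sO_Y\oplus\Omega_Y[-1]$$
in the derived category of $\sO_Y$-modules. This holds for every $p$. Tensoring with $\sE$, we get
$$
H^1_{dR}(Y,(F^*\sE,\nabla_{can}))\cong H^1(Y,\sE)\oplus H^0(Y,\Omega_Y\otimes\sE).
$$
By the Hodge filtration, the left side is an extension of a subspace of $H^1(Y,F^*\sE)$ by a subquotient of $H^0(Y,\Omega_Y\otimes F^*\sE)$. Hence it is zero.
\end{proof}

A ramified lifting does not provide this decomposition. Instead it provides a tower of sheaves of rings, along which only the constant functions can be lifted indefinitely.

\begin{proposition}\label{tower}
Let $V$ be a complete discrete valuation ring of characteristic zero with residue field $k$, and let $Y$ be the closed fiber of a smooth formal $V$-scheme $\sY$. There is a tower $\cdots\to\sA_2\to\sA_1=\sO_Y$ of sheaves of commutative $k$-algebras on $Y$ with the following properties.
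\begin{itemize}
\item[(i)] For each $n\geq1$ there is an exact sequence
$$
0\to\sO_Y\to\sA_{n+1}\to\sA_n\stackrel{\partial_n}{\longrightarrow}\Omega_Y ,
$$
in which $\sO_Y$ is an ideal of square zero and $\partial_n$ is a $k$-derivation. The module structures on $\sO_Y$ and $\Omega_Y$ are those given by the maps to $\sA_1$.
\item[(ii)] For $U$ connected, affine and \'etale over $Y$, the image of $\varprojlim_n\sA_n(U)$ in $\sO_Y(U)$ is $k$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\fS=W(k)[[u]]$, with the Frobenius lifting $\varphi(u)=u^p$. Send $u$ to a uniformizer of $V$ and let $I$ be the kernel of $\fS\to V$. Modulo $p$, the ideal $I$ is generated by a power of $u$. Let $K$ be the prismatic complex of $\sY$ relative to the prism $(\fS,I)$. It is a commutative algebra in the derived category of sheaves of $\fS$-modules on the \'etale site of $\sY$, which is that of $Y$. We use three results of Bhatt--Scholze. In the last two, $U$ is affine and \'etale over $Y$.
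\begin{enumerate}
\item There are isomorphisms $\sH^i(K\otimes^L_{\fS}V)\cong\Omega^i_{\sY/V}$ compatible with products, once a generator of $I$ is fixed \cite[Theorems 1.8(2) and 6.3]{BS}.
\item $R\Gamma(U,K)$, with its product and its Frobenius, is computed by a cosimplicial $\delta$-$\fS$-algebra $P^\bullet$ whose terms are $(p,I)$-complete and $(p,I)$-completely flat over $\fS$. This is the \v{C}ech--Alexander complex \cite[\S4 and Proposition 3.13]{BS}.
\item The linearized Frobenius $\varphi^*R\Gamma(U,K)\to R\Gamma(U,K)$ becomes an isomorphism after inverting $I$ \cite[Theorem 1.8(6)]{BS}.
\end{enumerate}
Put $K_n=K\otimes^L_{\fS}\fS/(p,u^n)$ and $\sA_n=\sH^0(K_n)$. The sheaves in (1) are flat over $V$, so $\sH^i(K_1)\cong\Omega^i_Y$. The triangles
$$
K_1\stackrel{u^n}{\longrightarrow}K_{n+1}\to K_n\to K_1[1]
$$
show that $K_n$ has no cohomology in negative degrees, and they give the exact sequences in (i).

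For $U$ as above put $C^\bullet=P^\bullet/p$. By (2), its terms are $u$-adically complete $k[[u]]$-algebras without $u$-torsion, and the Frobenius acts on them as the $p$-th power. The ring $\sA_n(U)=H^0(U,K_n)$ is the equalizer of the two coface maps $d_0,d_1:C^0/u^n\to C^1/u^n$. If $x\in\sA_n(U)$ and $\tilde x\in C^0$ lifts it, then $\partial_n(x)$ is the class of the cocycle
$$
u^{-n}(d_0\tilde x-d_1\tilde x)\bmod u .
$$
The Leibniz rule follows, since $d_0$ and $d_1$ are homomorphisms of $k$-algebras. The kernel of $\sA_{n+1}(U)\to\sA_n(U)$ lies in $u^nC^0/u^{n+1}C^0$, so it has square zero and the stated module structure. This proves (i).

Let $U$ be connected. The ring $M=\varprojlim_n\sA_n(U)$ is the equalizer of $d_0,d_1:C^0\to C^1$. It is $u$-adically separated and has no $u$-torsion. As $C^1$ has no $u$-torsion, we have $M\cap uC^0=uM$. Thus the image of $M$ in $\sO_Y(U)$ is $\overline M=M/uM$, which is therefore a domain. We write $\bar x$ for the image of $x\in M$. We shall see that every element of $\overline M$ is a $p$-th power in $\overline M$.

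The Frobenius of $k[[u]]$ is finite free, with basis $1,u,\dots,u^{p-1}$. Reducing (3) modulo $p$ and taking $H^0$, we find that $\varphi^*M\to M$ becomes an isomorphism after inverting $u$. So for $x\in M$ with $\bar x\neq0$ there is a relation
$$
u^cx=\sum_{i=0}^{p-1}u^ix_i^p,\qquad c\geq0,\quad x_i\in M .
$$
Write each nonzero $x_i$ as $u^{v_i}y_i$ with $y_i\in M$ and $\bar y_i\neq0$. The $i$-th term of the sum has $u$-adic order exactly $i+pv_i$, and these orders are distinct modulo $p$. Hence the smallest of them is $c$, it occurs for a single index $i$, and $\bar x=\bar y_i^{\,p}$. It follows that $\overline M\subset\bigcap_r\sO_Y(U)^{p^r}=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Assume that $g^*T_{\sX}$ is negligible. If $Y$ lifts to $W_2(k)$, then Lemma \ref{flow}, applied $r$ times, shows that the bundle $\sE$ of Lemma \ref{root} is negligible. This is a contradiction.

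In case (b) we may replace $k$ by $k'$, and then Proposition \ref{tower} applies. We construct compatible homomorphisms of $k$-algebras $\alpha_n:\sR\to\sA_n$, starting with $\alpha_1=\alpha$. Let $\alpha_n$ be given. The composite $\partial_n\circ\alpha_n$ is a derivation $\sR\to\Omega_Y$ with respect to $\alpha$. It is thus an element of $H^0(Y,\Omega_Y\otimes g^*T_{\sX})$, and so it vanishes. Therefore $\alpha_n$ takes values in the image sheaf of $\sA_{n+1}$, and $\sR\times_{\sA_n}\sA_{n+1}$ is a square zero extension of the $k$-algebra $\sR$ by $\sO_Y$. By \cite[III, Th\'eor\`eme 1.2.3]{Il}, such extensions are classified by
$$
\Ext^1_{\sR}(\Omega_{\sR},\sO_Y)=H^1(Y,g^*T_{\sX})=0 .
$$
So the extension splits, and a splitting gives $\alpha_{n+1}$.

In the limit, $\alpha$ factors through $\varprojlim_n\sA_n$. By Proposition \ref{tower} (ii) it takes values in $k$, contrary to the assumption on $g$.
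\end{proof}

Our negligible bundles will come from the following lemma. For projective $Y$ it is a known asymptotic vanishing statement, compare \cite{Fu}. We include a proof which covers proper $Y$.

\begin{lemma}\label{vanishing}
Let $f:Y\to S$ be a surjective morphism from a smooth proper variety to a smooth projective surface, and let $M$ be an ample line bundle on $S$. Then $f^*M^{-n}$ is negligible for $n\gg0$.
\end{lemma}
\begin{proof}
The sheaf $f_*\Omega_Y$ is torsion free, so $H^0(S,f_*\Omega_Y\otimes M^{-n})=0$ for $n\gg0$. Put $d=\dim Y$. By Serre duality and Serre vanishing, $H^1(Y,f^*M^{-n})$ is dual to $H^0(S,R^{d-1}f_*\omega_Y\otimes M^n)$ for $n\gg0$. It suffices to prove that $R^{d-1}f_*\omega_Y=0$.

The fibers of $f$ have dimension at most $d-1$, so $R^{d-1}f_*$ is right exact. Hence the fiber of $R^{d-1}f_*\omega_Y$ at a closed point $s$ is $H^{d-1}(Y,\omega_Y|_{Y_s})$. Let $Z$ be the largest effective divisor contained in the scheme $Y_s$. The kernel of $\sO_{Y_s}\to\sO_Z$ is supported in dimension at most $d-2$. So this group equals $H^{d-1}(Y,\omega_Y|_Z)$, which is dual to
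$$
\Ext^1(\sO_Z,\sO_Y)=H^0(Y,\sO_Y(Z)/\sO_Y).
$$
Suppose that $\sigma$ is a nonzero element of the last group. Near a suitable closed point $y\in Z$ it is represented by $w/z^e$, where $w$ is a unit, $z$ is an equation of a component of $Z$ through $y$, and $e>0$. Cut an affine neighborhood of $y$ by $d-2$ general quadrics through $y$. By Bertini's theorem, the result is an irreducible surface which contains $y$ and dominates $S$. Let $T$ be a smooth projective resolution of its closure in $Y$, and let $Z_T$ be the pull-back of $Z$.

The section $\sigma$ pulls back to a section of $\sO_T(Z_T)/\sO_T$, and this is nonzero above $y$. Let $Q>0$ be its polar divisor. We obtain a section of $\sO_T(Q)|_Q$ which does not vanish identically on any component of $Q$. So $Q$ has nonnegative degree on each of its components, and $Q^2\geq0$. But $Q$ is contracted by the generically finite morphism $T\to S$, so $Q^2<0$ by the Hodge index theorem. This contradiction proves the lemma.
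\end{proof}

\section{Covers of the Drinfeld plane}
Let $B$ be the blow-up of $\PP^2_k$ at its $p^2+p+1$ points with coordinates in $\F_p$. Let $E=\sum E_P$ be the exceptional divisor, and let $D=\sum D_\ell$ be the sum of the strict transforms of the lines defined over $\F_p$. The curves $D_\ell$ are pairwise disjoint, $D_\ell^2=-p$, and $D+E$ has simple normal crossings. Its complement is Drinfeld's half-plane.

Let $H$ be the pull-back of the class of a line, and put $H'=(p+1)H-E$. The three forms $x_i^px_j-x_ix_j^p$ generate the ideal sheaf of the blown up points. So $H$ and $H'$ are the pull-backs of the two hyperplane classes under an embedding $B\subset\PP^2\times\PP^2$. In particular $\lambda H+\mu H'$ is ample whenever $\lambda,\mu>0$. Each rational point lies on $p+1$ rational lines, and one finds
\begin{equation}\label{classes}
\begin{gathered}
E\sim(p+1)H-H',\qquad D\sim(p+1)H'-pH,\\
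K_B+D+E\sim(p-1)(H+H').
\end{gathered}
\end{equation}

For positive integers $a,b$ prime to $p$, let $\sX_{a,b}\to B$ be the root stack of order $a$ along $E$ and of order $b$ along $D$. It is a smooth Deligne--Mumford stack, defined over $\F_p$. Its \'etale charts are obtained by extracting an $a$-th root of a local equation of $E$ and a $b$-th root of a local equation of $D$. It carries Cartier divisors $\frac1aE$ and $\frac1bD$. Put
$$
L_a=(p-1)H-\tfrac1aE,\qquad L'_b=(p-1)H'-\tfrac1bD .
$$
The vector field in the next proof is the plane case of the one used by Hirokado \cite{Hi}. Its foliation on $B$, and the resulting filtration of the logarithmic tangent bundle, were studied by Langer \cite[\S11]{La}.

\begin{lemma}\label{sequence}
On $\sX_{a,b}$ there is an exact sequence of vector bundles
$$
0\to\sO(-L_a)\to T_{\sX_{a,b}}\to\sO(-L'_b)\to0,
$$
whose restriction over $B-E$ does not depend on $a$. For $a,b\geq4$, the $\Q$-divisors $L_a$ and $L'_b$ on $B$ are ample.
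\end{lemma}
\begin{proof}
The section $\delta=\sum x_i^p\,\partial/\partial x_i$ of $T_{\PP^2}(p-1)$ is invariant under $\GL_3(\F_p)$. In affine coordinates,
$$
\delta=(x^p-x)\partial_x+(y^p-y)\partial_y .
$$
It vanishes exactly at the rational points, and it is tangent to the rational lines.

At a point of $D$ not on $E$, take local coordinates $v,w$ with $D=\{w=0\}$. Then $\delta=\lambda\partial_v+\mu w\partial_w$ with $\lambda$ a unit. On the chart $w=\tau^b$ this is $\lambda\partial_v+b^{-1}\mu\tau\partial_\tau$, which is regular and does not vanish.

Near a point of $E$ we may, by symmetry, use the coordinates $x=s$, $y=sw$. There $E=\{s=0\}$, $D=\{w^p=w\}$, and
$$
\delta=(s^{p-1}-1)\,s\partial_s+s^{p-1}(w^p-w)\,\partial_w .
$$
The field $(w^p-w)\partial_w$ is tangent to $D$, so it stays regular on the root stack. On the chart $s=\sigma^a$ we have $s\partial_s=a^{-1}\sigma\partial_\sigma$. Hence $\sigma^{-1}\delta$ is regular and does not vanish along $\sigma=0$.

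Thus $\delta$ makes $\sO(-L_a)$ a subbundle of the tangent bundle. By \eqref{classes}, the canonical class of $\sX_{a,b}$ is
$$
K_B+(1-\tfrac1a)E+(1-\tfrac1b)D\sim L_a+L'_b,
$$
and this identifies the quotient. Again by \eqref{classes},
$$
L_a\sim_{\Q}\Big(p-1-\frac{p+1}{a}\Big)H+\frac1aH',\qquad
L'_b\sim_{\Q}\frac pbH+\Big(p-1-\frac{p+1}{b}\Big)H' .
$$
For $a,b\geq4$ all four coefficients are positive.
\end{proof}

From now on we fix integers $a,a',b\geq4$, all prime to $p$, with $a<a'$ and $\gcd(a,a')=1$.

\begin{definition}
An \emph{admissible cover} is a finite surjective morphism $\pi:S\to B$ from a smooth projective surface such that
$$
\pi^*E=aE_1+a'E_2,\qquad \pi^*D=bD_1,
$$
where $E_1,E_2,D_1$ are effective divisors and $E_1\cap E_2=\emptyset$.
\end{definition}

The stacks $\sX_{a,b}$ and $\sX_{a',b}$ agree over $B-E$. Let $\sX$ be the stack obtained by gluing them along this open substack. It is a smooth Deligne--Mumford stack of finite type, defined over $\F_p$, and it is not separated.

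\begin{proposition}\label{ample}
Let $\pi:S\to B$ be an admissible cover. Then $\pi$ lifts to a morphism $g:S\to\sX$, and there is an exact sequence
$$
0\to M_1^{-1}\to g^*T_{\sX}\to M_2^{-1}\to0
$$
with ample line bundles $M_1$ and $M_2$.
\end{proposition}
\begin{proof}
By the universal property of root stacks, the divisors $E_1,D_1$ define a morphism $S-E_2\to\sX_{a,b}$, and the divisors $E_2,D_1$ define a morphism $S-E_1\to\sX_{a',b}$. The two open sets cover $S$, and the morphisms agree on their intersection. This gives $g$. The sequences of Lemma \ref{sequence} glue as well, and their pull-back is a sequence as stated, with
$$
M_1=\sO_S\big((p-1)\pi^*H-E_1-E_2\big),\qquad M_2=\sO_S\big((p-1)\pi^*H'-D_1\big).
$$
We have $M_2\equiv\pi^*L'_b$, which is ample because $\pi$ is finite. For $M_1$ there are two expressions:
$$
M_1\equiv\pi^*L_a+\Big(\frac{a'}{a}-1\Big)E_2\equiv\pi^*L_{a'}-\Big(1-\frac{a}{a'}\Big)E_1 .
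$$
By the first, $M_1$ has positive degree on every curve not contained in $E_2$. A curve contained in $E_2$ is disjoint from $E_1$, so $M_1$ has positive degree on it by the second. The first expression is the sum of an ample and an effective class, so also $M_1^2>0$. The Nakai--Moishezon criterion shows that $M_1$ is ample.
\end{proof}

\begin{theorem}\label{admissible}
Let $S\to B$ be an admissible cover. There is no dominant rational map from a liftable smooth proper variety to $S$.
\end{theorem}
\begin{proof}
We show first that $S$ contains no rational curve. Let $c:\PP^1\to S$ be nonconstant. Then $g\circ c$ is nonconstant, since $\pi\circ c$ is. Lemma \ref{root} gives a bundle $\sE$ on $\PP^1$ with $H^0(\PP^1,\Omega_{\PP^1}\otimes\sE)\neq0$. So $\sE$, and hence $F^{r*}\sE\cong c^*g^*T_{\sX}$, has a subsheaf of positive degree. This is impossible, because $c^*g^*T_{\sX}$ is an extension of line bundles of negative degree.

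By a theorem of Abhyankar, a rational map from a smooth variety to a projective variety without rational curves is a morphism; see \cite[VI.1]{Ko}. It remains to consider a surjective morphism $f:Y\to S$ with $Y$ smooth and proper.

Let $\Phi:\sX\to\sX$ be the $k$-linear Frobenius given by the model of $\sX$ over $\F_p$. The tangent bundle is defined over $\F_p$, so $\Phi^*T_{\sX}\cong F^*T_{\sX}$. The morphism $g_m=\Phi^m\circ g\circ f:Y\to\sX$ is nonconstant, and Proposition \ref{ample} gives an exact sequence
$$
0\to f^*M_1^{-p^m}\to g_m^*T_{\sX}\to f^*M_2^{-p^m}\to0 .
$$
By Lemma \ref{vanishing}, $g_m^*T_{\sX}$ is negligible for $m\gg0$. By Theorem \ref{obstruction}, $Y$ is not liftable.
\end{proof}

\section{A simply connected surface}
We construct an admissible cover in two steps. The first step separates each curve $E_P$ into several copies, and the second gives these copies the multiplicities $a$ and $a'$. Coprime multiplicities play a similar role in Campana's simply connected fibrations of general type \cite{Ca}.

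Fix a prime $l\neq p$. Choose a smooth plane curve $C$ of degree $l$ which avoids the rational points and is transversal to the rational lines. We regard it as a curve on $B$. Then $C+D+E$ has simple normal crossings and $C\cap E=\emptyset$. Let
$$\rho:S_0\to B$$
be the cyclic cover of degree $l$ branched along $C$. The surface $S_0$ is smooth, and $\rho^{-1}(E_P)$ is a disjoint union of $l$ copies of $E_P\cong\PP^1$. Choose one copy for each $P$. Let $\Gamma_1$ be the sum of the chosen copies, let $\Gamma_2$ be the sum of all the others, and let $\Gamma_3=\rho^*D$. These three divisors are smooth, $\Gamma=\Gamma_1+\Gamma_2+\Gamma_3$ has simple normal crossings, and $\Gamma_1\cap\Gamma_2=\emptyset$. Put
$$(m_1,m_2,m_3)=(a,a',b).$$

The second step is Kawamata's covering construction \cite{Ka}. Take a divisor $A$ on $S_0$ such that each $m_iA-\Gamma_i$ is very ample. Take general members $\Lambda_{i1},\Lambda_{i2}\in|m_iA-\Gamma_i|$, so that $\Gamma+\sum\Lambda_{ij}$ has simple normal crossings. Let $\phi_{ij}$ be a rational function with divisor $\Gamma_i+\Lambda_{ij}-m_iA$, and let
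$$\psi:S\to S_0$$
be the normalization of $S_0$ in the field generated by the six roots $\phi_{ij}^{1/m_i}$.

\begin{lemma}\label{kawamata}
The cover $\psi$ is Galois of degree $(m_1m_2m_3)^2$, and it is \'etale outside $\Gamma+\sum\Lambda_{ij}$. The surface $S$ is smooth, and each of $\psi^*\Gamma_i$, $\psi^*\Lambda_{ij}$ is $m_i$ times a smooth divisor. In particular, $\rho\circ\psi:S\to B$ is an admissible cover.
\end{lemma}
\begin{proof}
The function $\phi_{ij}$ has a simple zero along $\Lambda_{ij}$, and the other five functions are units at the generic point of this curve. The degree follows by Kummer theory.

Let $x\in S_0$ be a closed point. Up to a unit and an $m_i$-th power, $\phi_{ij}$ is the product of local equations of $\Gamma_i$ and $\Lambda_{ij}$ at $x$. If $x\in\Gamma_i$, then $x$ lies on at most one of $\Lambda_{i1},\Lambda_{i2}$. So over the completed local ring at $x$, adjoining the roots of $\phi_{i1}$ and $\phi_{i2}$ amounts to adjoining $m_i$-th roots of the equations of those of $\Gamma_i,\Lambda_{i1},\Lambda_{i2}$ which pass through $x$. Altogether at most two branch curves pass through $x$, and their equations are part of a system of parameters. Hence $\psi$ has the local form $(v,w)\mapsto(v^m,w^{m'})$, where each exponent is $1$ or the integer $m_i$ attached to a branch curve. The remaining assertions follow.
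\end{proof}

To compute $\pi_1(S)$ we use twice an observation which goes back to Abhyankar \cite{Ab}. If the inverse image of a branch curve in a Galois cover is irreducible, then its inertia group is normal in the Galois group.

\begin{lemma}\label{no cover}
Let $T\to S_0$ be a finite Galois cover by a normal variety. Suppose that it is \'etale outside $\Gamma$, and that the inertia groups over the components of $\Gamma_i$ have order dividing $m_i$. Then $T=S_0$.
\end{lemma}
\begin{proof}
Let $\widetilde T$ be the Galois closure of $T$ over $B$. Its function field is the compositum of the conjugates of $k(T)$ over $k(B)$. Since $\Gamma=\rho^{-1}(D+E)$ is stable under $\Gal(S_0/B)$, the cover $\widetilde T\to S_0$ is \'etale outside $\Gamma$ and tame along $\Gamma$. So $\widetilde T\to B$ is \'etale outside $C+D+E$ and tame along this divisor. Put $G=\Gal(\widetilde T/B)$ and $G_0=\Gal(\widetilde T/S_0)$.

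We claim that the inverse image $\widetilde C$ of $C$ in $\widetilde T$ is irreducible. By Abhyankar's lemma, each completed local ring of $\widetilde T$ lies between $k[[v,w]]$ and some $k[[v^{1/m},w^{1/m}]]$, where the branch divisor is contained in $\{vw=0\}$. Hence only one branch of $\widetilde C$ passes through any of its points, and its irreducible components are disjoint. On the other hand, $\widetilde C$ is the inverse image of an ample curve under the surjection $\widetilde T\to\PP^2$. It is therefore connected, as one sees from the Stein factorization. This proves the claim.

The inertia group $I$ of $\widetilde C$ is thus normal in $G$. It has order $l$ and meets $G_0$ trivially, because $\widetilde T\to S_0$ is \'etale at the generic point of $\widetilde C$. Hence $G=G_0\times I$. The group $N=\Gal(\widetilde T/T)$ is normal in $G_0$. So
$$
T_0=\widetilde T/(N\times I)
$$
is a Galois cover of $B$ with group $G_0/N=\Gal(T/S_0)$. It is unramified along $C$, and $k(T)$ is the compositum of $k(T_0)$ and $k(S_0)$.

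The cover $\rho$ is \'etale over the generic point of $E_P$. So the ramification index of $T_0/B$ along $E_P$ equals that of $T/S_0$ along any curve above $E_P$. One such curve lies in $\Gamma_1$ and another lies in $\Gamma_2$. The index therefore divides both $a$ and $a'$, and it equals $1$.

By purity of the branch locus, $T_0\to B$ is \'etale outside the smooth divisor $D$, and it is tame along $D$. So $T_0$ is smooth, and the reduced inverse image of $D_\ell$ is \'etale over $D_\ell\cong\PP^1$. It is thus a disjoint union of curves $D'$ which map isomorphically onto $D_\ell$. If $e$ is the ramification index along $D_\ell$, then
$$
e\,(D')^2=D_\ell^2=-p .
$$
As $e$ is prime to $p$, we get $e=1$. So $T_0$ is \'etale over the smooth projective rational surface $B$. Hence $T_0=B$ and $T=S_0$.
\end{proof}

\begin{theorem}\label{surface}
The surface $S$ is simply connected, and it admits no dominant rational map from a liftable smooth proper variety.
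\end{theorem}
\begin{proof}
The second statement follows from Lemma \ref{kawamata} and Theorem \ref{admissible}. For the first, take a connected finite \'etale cover of $S$, and let $T$ be its Galois closure over $S_0$. Since $S/S_0$ is Galois, $T$ is still \'etale over $S$. Put $G=\Gal(T/S_0)$.

The reduced inverse image of $\Lambda_{ij}$ in $T$ is smooth by Lemma \ref{kawamata}. It is ample, hence connected, and so it is irreducible. Its inertia group $I_{ij}$ is therefore a normal subgroup of $G$ of order $m_i$. The product $I$ of these six normal subgroups has order at most $(m_1m_2m_3)^2$. The cover $T/I\to S_0$ is unramified along the curves $\Lambda_{ij}$. By purity it satisfies the hypotheses of Lemma \ref{no cover}, so $G=I$. Thus
$$
\deg(T/S_0)\leq(m_1m_2m_3)^2=\deg(S/S_0),
$$
and $T=S$.
\end{proof}

\section{Applications}
Let $S$ be the surface of Theorem \ref{surface}. Because $S$ is simply connected, multiplying a variety by a power of $S$ does not change its fundamental group. We use this to pass the property of $S$ on to a cover of any given variety, and to all subvarieties of that cover at once.

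\begin{theorem}\label{covers}
Let $Z/k$ be a smooth projective variety of dimension $n\geq2$. There are a smooth projective variety $X$ and a finite surjective morphism $X\to Z$ such that:
\begin{itemize}
\item[(i)] $\pi_1(X)\to\pi_1(Z)$ is an isomorphism;
\item[(ii)] no subvariety of $X$ of dimension at least two admits a dominant rational map from a liftable smooth proper variety.
\end{itemize}
\end{theorem}
\begin{proof}
Put $N=3n$ and $P=Z\times S^N$, with projections $q_1,\dots,q_N:P\to S$. Fix a very ample line bundle $\sO(1)$ on $P$. Let $X\subset P$ be the zero scheme of $2N$ general sections of $\sO(n)$. By Bertini's theorem, $X$ and the intermediate intersections are smooth and connected, and $\dim X=n$. A smooth ample divisor in a smooth projective variety of dimension at least three has the same fundamental group as the variety \cite[Expos\'e XII]{SGA2}. Together with the K\"unneth formula, this gives
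$$
\pi_1(X)\cong\pi_1(P)\cong\pi_1(Z)\times\pi_1(S)^N=\pi_1(Z).
$$

A subvariety of $P$ of positive dimension imposes at least $n+1$ conditions on the sections of $\sO(n)$, since any $n+1$ distinct points do. As $\dim Z=n$, at each step a general section vanishes on no positive dimensional component of any fiber over $Z$ of the previous intersection. The fibers of $P\to Z$ have dimension $2N$, so those of $X\to Z$ are finite. Hence $X\to Z$ is finite and surjective, and (i) holds.

Call a plane $\Pi\subset T_xP$ \emph{bad} if none of the differentials $dq_i$ is injective on it. The pairs of linearly dependent vectors in a two dimensional vector space form a variety of dimension three. Counting bases of $\Pi$, we see that the pairs $(x,\Pi)$ with $\Pi$ bad form a family of dimension at most
$$
(n+2N)+(2n+3N-4)=6N-4 .
$$
For a section of $\sO(n)$, to vanish at $x$ with differential zero on $\Pi$ is three linear conditions. For $2N$ sections this makes $6N$ conditions. So a general $X$ has no bad tangent plane.

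Let $X'\subset X$ be a subvariety of dimension at least two. Choose a smooth point of $X'$ and a tangent plane to $X'$ there. Some $dq_i$ is injective on this plane, so $q_i:X'\to S$ is dominant. A variety which rationally dominates $X'$ then rationally dominates $S$. Now (ii) follows from Theorem \ref{surface}.
\end{proof}

\begin{corollary}\label{groups}
Let $G$ be the fundamental group of a smooth projective variety over $k$, and let $n\geq2$. There is a smooth projective variety $X$ of dimension $n$ with $\pi_1(X)\cong G$, such that every rational map from a liftable smooth proper variety to $X$ has image of dimension at most one.
\end{corollary}
\begin{proof}
Multiply the given variety by $\PP^n$, and cut the product down to dimension $n$ by general very ample divisors. The result $Z$ has fundamental group $G$. Apply Theorem \ref{covers} to $Z$.
\end{proof}

\begin{remark}
Smooth complete intersections and products of smooth projective curves are liftable. So for the varieties $X$ above, including the simply connected ones, no subvariety of dimension at least two is rationally dominated by a smooth complete intersection, by a product of curves, or by a product of such varieties.
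\end{remark}

Finally, Theorem \ref{obstruction} gives an intrinsic necessary condition for a variety to lift. For liftings to $W_2(k)$ it is a consequence of \cite{DI}, as in \cite{Ar}. The point is that it persists over bases of arbitrary ramification.

\begin{corollary}
Let $Y$ be a liftable smooth variety of positive dimension. Then for every $m\geq0$,
$$
H^1(Y,F^{m*}T_Y)\neq0\qquad\text{or}\qquad H^0(Y,\Omega_Y\otimes F^{m*}T_Y)\neq0 .
$$
\end{corollary}
\begin{proof}
Apply Theorem \ref{obstruction} to the relative Frobenius $Y\to Y^{(p^m)}$. The pull-back of the tangent bundle of $Y^{(p^m)}$ is $F^{m*}T_Y$.
\end{proof}

\end{document}
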